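\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbB}{\mathbb{B}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SL}{SL}

\title[Unstable Kähler--Einstein metrics]{Unstable Kähler--Einstein metrics on Fano manifolds of Picard number one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In every complex dimension at least three, we find Fano manifolds with Picard number one and finite automorphism group whose Kähler--Einstein metric is linearly unstable for the Ricci flow. They include cubic threefolds and hypersurfaces of every even degree at least four. The instability comes from the boundary of the K-moduli space: if a K-polystable Fano variety has transverse nodes, its non-$\bbQ$-Cartier divisors produce small eigenvalues of the Hodge Laplacian on its smoothings. In particular, Einstein metrics of fixed positive Einstein constant and fixed volume on a given manifold need not have a uniform spectral gap on two-forms.
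\end{abstract}

\maketitle

\section{Introduction}

Einstein metrics of positive scalar curvature are critical points of Perelman's entropy $\nu$, and they are the simplest singularity models of the Ricci flow. Such a metric is called \emph{linearly unstable} if the second variation of $\nu$ is positive in some direction. It is then dynamically unstable: a non-trivial ancient solution of the normalized flow emerges from it \cite{Kro}. Cao, Hamilton and Ilmanen \cite{CHI} computed the second variation and began the work of deciding which of the known Einstein metrics are stable.

Fano manifolds supply a large share of these metrics. K-stability decides whether a Fano manifold has a Kähler--Einstein metric (see \cite{Xu}), but it concerns Kähler perturbations only, and says nothing about stability among all Riemannian metrics. It was observed in \cite{CHI} that a Kähler--Einstein Fano manifold with $b_2\geq 2$ is always linearly unstable, since each primitive harmonic $(1,1)$-form gives an unstable direction. Hall and Murphy \cite{HM} extended this to Kähler--Ricci solitons.

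This leaves the case $b_2=1$. It is understood for Hermitian symmetric spaces, where the spectrum is given by representation theory \cite{CH}. For instance, among the hypersurfaces examined in \cite{CHI}, the quadric $Q^3$ is unstable and the quadric $Q^4$ is not. For hypersurfaces of higher degree, and more generally when the automorphism group is finite, the metric is not explicit and neither topology nor symmetry suggests a destabilizing direction. To our knowledge it was not known whether any such manifold is unstable. We show that many are.

Throughout, we normalize Einstein metrics by $\Ric(g)=g$. We call \emph{index} of $g$ the maximal dimension of a space of symmetric tensors on which the second variation of $\nu$ is positive definite.

\begin{thm}\label{thm:examples}
Each of the following families contains smooth members with a linearly unstable Kähler--Einstein metric:
\begin{enumerate}
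\item cubic threefolds, where the index can be at least five;
\item $n$-dimensional intersections of $l$ quadrics, for $n\geq 3$ and $\frac{n+1}{3}<l\leq n$;
\item hypersurfaces of degree $d$ in $\bbP^{db-1}$, for every even $d\geq 4$ and every $b\geq 3$.
\end{enumerate}
\end{thm}

All these manifolds have $b_2=1$ by the Lefschetz theorem, and finite automorphism group \cite{Ben}. The second item covers every dimension $n\geq 3$. This is optimal, since $\bbP^1$ and $\bbP^2$ are the only Fano manifolds of smaller dimension with $b_2=1$.

The theorem follows from an extension of the criterion $b_2\geq 2$ to the boundary of the moduli space. We say that an $n$-dimensional variety has \emph{transverse nodes} if its germ at each singular point is analytically isomorphic to the germ at the origin of
\[ \bbC^{n-3}\times\{z_1z_2=z_3z_4\}. \]

\begin{thm}\label{thm:main}
Let $(X_t)$ be a flat family of Fano varieties over a smooth pointed curve. Assume that $X_t$ is smooth and Kähler--Einstein for $t\neq 0$, and that $X_0$ is K-polystable with transverse nodes. Let $r$ be the rank of the divisor class group $\Cl(X_0)$. Then the first $r$ eigenvalues of the Hodge Laplacian on real two-forms of $X_t$, counted with multiplicity and including zero, tend to zero as $t\to 0$. For small $t\neq 0$, the index of the Kähler--Einstein metric of $X_t$ is at least $r-1$.
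\end{thm}

Only $b_2(X_t)$ of these eigenvalues vanish, so the result also bears on spectral geometry. Under bounds on the sectional curvature and the diameter, small positive eigenvalues on differential forms occur only through collapsing \cite{CoC}. It is natural to ask whether a bound on the Ricci curvature is enough. Honda and Mondino \cite{HoM} proved that it is for one-forms in dimension four. For two-forms in higher dimension, even the Einstein equation is not enough.

\begin{cor}\label{cor:gap}
In every even dimension at least six, there is a closed simply connected manifold with a sequence of metrics $g_i$, all of the same volume and with $\Ric(g_i)=g_i$, whose first positive eigenvalue on two-forms tends to zero.
\end{cor}

Let us describe the mechanism. A Weil divisor on $X_0$ defines a cohomology class on the smooth locus. We represent it by a closed form of size $O(\rho^{-2})$, where $\rho$ is the distance to the singular set. The class need not survive on $X_t$, so the form has to be cut off. The singular set has real codimension six, so cutting off across one dyadic scale costs a bounded amount of energy, and spreading the cut over many scales costs arbitrarily little. There is no room to spare in this count. The main point is therefore to obtain the bound $O(\rho^{-2})$ with no loss, uniformly along a singular set of positive dimension.

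The loss of two-dimensional classes when nodes are smoothed is classical \cite{Cle}. For Calabi--Yau threefolds, physicists interpret it as vector fields acquiring a mass \cite{GMS}, and Theorem~\ref{thm:main} is in the spirit of that picture. Our analytic tools are the results of Donaldson and Sun on limits of Kähler--Einstein manifolds \cite{DS1,DS2}, in particular their three circle argument, and the volume estimate of Cheeger, Jiang and Naber \cite{CJN}. We do not need precise asymptotics of the singular metric such as those of \cite{HS}.

The singular varieties are easy to write down. For cubic threefolds we use the Segre cubic. For intersections of quadrics we let one quadric drop to rank four. For hypersurfaces we use a general equation of the form
\[ f_1f_2=f_3f_4. \]
We prove that it is K-stable by specializing it to a spherical variety, where Delcroix's criterion \cite{Del} reduces K-polystability to the sign of one number.

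Theorem~\ref{thm:main} gives only a lower bound on the index. We make no claim about members of these families far from the singular ones.

\section{Recollections on Kähler--Einstein Fano manifolds}

\subsection{The second variation}

Let $(X,J,g)$ be a compact Kähler manifold with $\Ric(g)=g$, and let $\Delta=dd^*+d^*d$. On a trace-free and divergence-free symmetric tensor $h$, the second variation of $\nu$ is a positive multiple of
\[ \int_X\langle (2-\Delta_L)h,h\rangle, \]
where $\Delta_L$ is the Lichnerowicz Laplacian \cite{CHI,CH}. If $\alpha$ is a real, primitive, coclosed $(1,1)$-form, then $h=\alpha(\cdot,J\cdot)$ is trace-free and divergence-free, and $\Delta_Lh=(\Delta\alpha)(\cdot,J\cdot)$, see \cite{Koi} or \cite[Chapter~12]{Bes}. The following consequence is standard.

\begin{lem}\label{lem:index}
If $\Delta$ has $r$ eigenvalues smaller than $2$ on real two-forms, then the index of $g$ is at least $r-1$.
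\end{lem}

\begin{proof}
The Bochner--Kodaira formula gives $\Delta\geq 2q$ on $(0,q)$-forms. Hence $\Delta\geq 2$ on one-forms, and therefore on functions of mean zero. Let $\alpha$ be a real eigenform of degree two, with eigenvalue smaller than $2$ and orthogonal to the Kähler form. Its $(0,2)$-part, its trace and $d^*\alpha$ satisfy the same eigenvalue equation, so they vanish. Thus $\alpha$ is a primitive coclosed $(1,1)$-form.
\end{proof}

\subsection{Limits of Kähler--Einstein manifolds}\label{sec:limits}

Let $(X_t)$ be as in Theorem~\ref{thm:main}, of complex dimension $n$. The \emph{density} of a point in a limit space is the limit, as $s\to0$, of the ratio between the volume of the ball of radius $s$ and that of the Euclidean ball. We use the following results.

\smallskip
(a) The variety $X_0$, with its singular Kähler--Einstein metric, is the Gromov--Hausdorff limit of $X_t$. The convergence is smooth on compact subsets of the smooth locus, and the limit metric has bounded local potentials \cite{DS1,SSY,LWX}.

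\smallskip
(b) The Bishop--Gromov inequality holds on $X_0$ and on limits of its rescalings, and volumes of balls converge. A rescaled limit in which the volume ratio at a point $z$ is independent of the radius is a metric cone with vertex $z$ \cite{CC}.

\smallskip
(c) Let $Z$ be a pointed limit of rescalings of $X_0$ by factors tending to infinity. By a diagonal argument it is also a limit of rescalings of the $X_t$, so \cite[Section~2]{DS2} applies. The space $Z$ is a normal complex space, and the convergence is smooth on its smooth locus. Holomorphic functions with bounded $L^2$ norm on balls subconverge locally uniformly. Conversely, a germ of holomorphic function on $Z$ is, on a small ball, a uniform limit of holomorphic functions on the approximating spaces. If $Z$ is a metric cone, it is a Ricci-flat Kähler cone $\bbC^j\times Z'$ whose set of vertices is $\bbC^j\times\{o\}$. A holomorphic function on a ball centered at a vertex is then an $L^2$-orthogonal sum of homogeneous ones.

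\smallskip
(d) The density of a point of $X_0$, or of the vertex of an $n$-dimensional Ricci-flat Kähler cone, equals $\widehat{\mathrm{vol}}/n^n$, where $\widehat{\mathrm{vol}}$ is the normalized volume of the singularity. For a cone, the Reeb valuation is the minimizer of the normalized volume, unique up to scaling \cite{HS,LiXu,XZ}. A klt threefold singularity has $\widehat{\mathrm{vol}}=16$ if and only if it is a node \cite{LiuXu}.

\smallskip
(e) Fix $\epsilon,s_0>0$ and $k\geq 0$. Let $S\subset X_0$ be the set of points $p$ such that no ball $B(p,s)$ with $s\leq s_0$ is $\epsilon s$-close to a ball centered at a vertex of a cone splitting off $\bbR^{k+1}$. Then the $s$-neighborhood of $S$ has volume $O(s^{2n-k})$ \cite{CJN}.

\section{Degenerations with transverse nodes}

In this section we prove Theorem~\ref{thm:main}. Let $\Sigma$ be the singular locus of $X_0$, which is a compact complex manifold of dimension $n-3$. We may assume that it is not empty, since otherwise $r=b_2(X_t)$. Let $X^\circ=X_0\setminus\Sigma$, and let $\rho$ be the distance to $\Sigma$.

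\subsection{The metric near the singular locus}

\begin{lem}\label{lem:cone}
Let $p_i\in\Sigma$ and $s_i\to0$. After passing to a subsequence, $(X_0,p_i)$ with distances divided by $s_i$ converges to a Ricci-flat Kähler cone $Z=\bbC^{n-3}\times Z'$, where $Z'$ is the node. The set $\Sigma$ converges to $\bbC^{n-3}\times\{o\}$. Homogeneous holomorphic functions on $Z$ have degrees in $\frac12\bbZ$.
\end{lem}

\begin{proof}
The product of $\bbC^{n-3}$ with the node has a Ricci-flat Kähler cone metric of density $16/27$. By (d), every point of $\Sigma$ has density $16/27$. The Bishop--Gromov ratios are continuous in the center and monotone in the radius. By Dini's theorem, they converge to $16/27$ uniformly on $\Sigma$.

Let $Z$ and $\Sigma_\infty\subset Z$ be subsequential limits of $X_0$ and $\Sigma$. By (b), $Z$ is a cone of density $16/27$ and each point of $\Sigma_\infty$ is a vertex. Write $Z=\bbC^j\times Z'$ as in (c), with base point $(0,o)$, so that $\Sigma_\infty\subset\bbC^j\times\{o\}$.

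We work in the rescaled metrics. By (c), for some $\epsilon>0$ there are holomorphic maps $F_i:B(p_i,\epsilon)\to\bbC^j$, vanishing at $p_i$ and converging to the projection. On $\Sigma_\infty$, the norm of the projection is the distance to the base point. So for large $i$ we have $|F_i|>\epsilon/4$ at the points of $\Sigma\cap B(p_i,\epsilon)$ outside $B(p_i,\epsilon/2)$. It follows that
\[ F_i:\Sigma\cap B(p_i,\epsilon)\cap\{|F_i|<\epsilon/4\}\longrightarrow\{z\in\bbC^j : |z|<\epsilon/4\} \]
is proper. Since $s_i\to 0$, its source lies in an affine open subset of $X_0$ for large $i$. Its compact fibers are therefore finite, and $j\geq n-3$.

A Ricci-flat Kähler cone of dimension at most two is flat, with density the inverse of an integer. Hence $\dim Z'=3$ and $j=n-3$. The finite map above is then surjective, so $\Sigma_\infty$ contains a neighborhood of the base point in $\bbC^{n-3}\times\{o\}$. The same argument applies at every point of the closed set $\Sigma_\infty$, so $\Sigma_\infty=\bbC^{n-3}\times\{o\}$.

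Finally, $Z'$ has density $16/27$. By (d) it is the node, and its four coordinates have degree $3/2$.
\end{proof}

The unit ball of such a cone is not a ball in a cone splitting off $\bbR^{2n-5}$. By Lemma~\ref{lem:cone} and compactness, $\Sigma$ is contained in a set $S$ as in (e), with $k=2n-6$. We obtain
\begin{equation}\label{eq:tube}
\Vol\{\rho<s\}\leq Cs^6 .
\end{equation}

Next we show that a holomorphic function satisfies a doubling estimate uniformly along $\Sigma$. We write $I_f(p,s)$ for the mean value of $|f|^2$ on $B(p,s)$.

\begin{lem}\label{lem:doubling}
Let $f\neq 0$ be holomorphic on a connected open set $U\subset X_0$, and let $K\subset\Sigma\cap U$ be compact. There are $C,s_*>0$ such that
\[ I_f(p,s)\leq C\,I_f(p,s/2) \]
for all $p\in K$ and all $s\leq s_*$ which are powers of $2$.
\end{lem}

\begin{proof}
The singularities are canonical and the potentials are bounded. So $|f|^{-2\epsilon}$ is integrable near $K$ for some $\epsilon>0$. Balls of radius $s$ have volume at least $cs^{2n}$, so Jensen's inequality gives $I_f(p,s)^{-\epsilon}\leq Cs^{-2n}$. That is,
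\begin{equation}\label{eq:lower}
I_f(p,s)\geq c\,s^{2n/\epsilon}
\end{equation}
for $p\in K$ and small $s$.

Fix $\mu>n/\epsilon$ with $\mu\notin\frac12\bbZ$. Call a scale $s$ \emph{good} at $p$ if $I_f(p,s)\leq 4^{\mu}I_f(p,s/2)$. We claim that there is $s_1>0$ such that, if $s\leq s_1$ is good at $p\in K$, then so is $s/2$. This is the three circle argument of \cite{DS2}, with a moving base point.

Suppose not. Then there are $p_i\in K$ and $s_i\to0$ with $s_i$ good and $s_i/2$ not good. Rescale by $s_i$, and normalize $f$ by $I_f(p_i,s_i/2)=1$. By Lemma~\ref{lem:cone} and (c), a subsequence converges to a holomorphic function on the unit ball of $Z$ whose mean squares satisfy
\[ I(1)\leq 4^\mu,\qquad I(1/2)=1,\qquad I(1/4)\leq 4^{-\mu}. \]
We have $I(s)=\sum_{a\in\frac12\bbZ}c_as^{2a}$ with $c_a\geq0$. The Cauchy--Schwarz inequality gives $I(1/2)^2\leq I(1)I(1/4)$, and equality must hold. So the sum has a single term, with $a=\mu$. This contradiction proves the claim.

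We may take $s_1$ to be a power of $2$. If none of the scales $s_1,s_1/2,\dots,2^{1-k}s_1$ is good at $p$, then $I_f(p,2^{-k}s_1)\leq C4^{-\mu k}$. By \eqref{eq:lower}, this bounds $k$ independently of $p$. All sufficiently small powers of $2$ are thus good at every point of $K$.
\end{proof}

\subsection{The closed form attached to a divisor}

Let $D\subset X_0$ be a prime divisor, and let $\bbB$ be the unit ball of $\bbC^n$.

\begin{lem}\label{lem:charts}
There is a constant $C$ with the following property. Every $x\in X^\circ$ has a neighborhood $V_x\subset B(x,\rho(x)/2)$ with a biholomorphism $V_x\to\bbB$ sending $x$ to $0$, in which
\[ C^{-1}g_{\mathrm{eucl}}\leq\rho(x)^{-2}g\leq Cg_{\mathrm{eucl}} \]
and the Euclidean volume of $D$ is at most $C$.
\end{lem}

\begin{proof}
It suffices to show that every sequence $x_i$ has a subsequence admitting such charts with a common constant. This is clear if a subsequence converges in $X^\circ$, so assume $\rho_i=\rho(x_i)\to0$. Let $p_i\in\Sigma$ be nearest to $x_i$. We may assume that $p_i$ converges, and we choose a non-zero holomorphic function $f$ near the limit which vanishes on $D$.

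Rescale by $\rho_i$ and apply Lemma~\ref{lem:cone}. The points $x_i$ subconverge to a point $x_\infty\in Z$ at distance one from $\bbC^{n-3}\times\{o\}$. This is a smooth point. Approximating a small holomorphic chart at $x_\infty$ gives charts at $x_i$ with the required bounds on the metric.

Let $R_i\in[4\rho_i,8\rho_i)$ be a power of $2$, and let $f_i=f/I_f(p_i,R_i)^{1/2}$. By Lemma~\ref{lem:doubling}, the mean square of $f_i$ on $B(p_i,2R_i)$ is bounded. So $f_i$ subconverges to a non-zero holomorphic function on a ball of $Z$ containing the chart. Since $Z$ is normal, the limit does not vanish identically near $x_\infty$. Hence $\log|f_i|$ converges in $L^1_{\mathrm{loc}}$ on the chart. By the Poincaré--Lelong formula, the divisors of the $f_i$ have bounded volume on a smaller chart. They contain $D$, which proves the lemma.
\end{proof}

\begin{prop}\label{prop:form}
The class of $D$ in $H^2(X^\circ,\bbR)$ is represented by a smooth closed form $\alpha$ with $|\alpha|\leq C\rho^{-2}$.
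\end{prop}

\begin{proof}
For $0<a<1$, let $aV_x$ denote the preimage of $a\bbB$ in $V_x$. Take a maximal family of disjoint balls $B(x_j,\eta\rho(x_j))$, with $\eta>0$ small, and write $V_j=V_{x_j}$. The sets $\frac18V_j$ cover $X^\circ$. By volume comparison, the $V_j$ form a locally finite family of bounded multiplicity. Using a fixed bump function in each chart, we obtain a partition of unity $(\psi_j)$ with $\psi_j$ supported in $\frac14V_j$ and
\[ |d\psi_j|\leq C\rho^{-1},\qquad |dd^c\psi_j|\leq C\rho^{-2}. \]

The current of integration $[D]$ has bounded mass in each chart. So there are plurisubharmonic functions $u_j$ on $\frac12V_j$ with $dd^cu_j=[D]$, whose Euclidean $L^1$ norms are bounded independently of $j$. Set
\[ \alpha=[D]-dd^c\Big(\sum_j\psi_ju_j\Big). \]
This is a closed current cohomologous to $[D]$. Near a point of the support of $\psi_k$, it equals
\[ -\sum_j dd^c\big(\psi_j(u_j-u_k)\big). \]
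If the point also lies in the support of $\psi_j$, a ball of radius $c\rho$ around it is contained in $\frac12V_j\cap\frac12V_k$. On this ball $u_j-u_k$ is pluriharmonic, and the mean of its absolute value is bounded. Thus $|u_j-u_k|\leq C$ and $|d(u_j-u_k)|\leq C\rho^{-1}$ at the point. It follows that $\alpha$ is smooth and that $|\alpha|\leq C\rho^{-2}$.
\end{proof}

\subsection{Small eigenvalues}

The map $\Cl(X_0)\otimes\bbR\to H^2(X^\circ,\bbR)$ is injective. Indeed, let $Y$ be the blowup of $X_0$ along $\Sigma$. It is smooth and $H^1(Y,\mathcal{O}_Y)=0$, so $\mathrm{Pic}(Y)\otimes\bbR$ injects into $H^2(Y,\bbR)$. The kernel of $H^2(Y,\bbR)\to H^2(X^\circ,\bbR)$ is spanned by the exceptional divisors, and injectivity follows.

Choose prime divisors forming a basis of $\Cl(X_0)\otimes\bbR$, and let $\alpha_1,\dots,\alpha_r$ be the forms given by Proposition~\ref{prop:form}. By Poincaré duality, there are closed $(2n-2)$-forms $\theta_1,\dots,\theta_r$, compactly supported in $X^\circ$, with $\int\alpha_i\wedge\theta_j=\delta_{ij}$.

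For large $T$, let $\chi$ be a smooth function with compact support in $X^\circ$ such that $\chi=1$ where $\rho\geq e^{-T}$, $\chi=0$ where $\rho\leq e^{-2T}$, and $|d\chi|\leq 2/(T\rho)$. By \eqref{eq:tube}, the integral of $\rho^{-6}$ over $\{s\leq\rho\leq 2s\}$ is bounded independently of $s$. For $a\in\bbR^r$, the form $\beta_a=\chi\sum_i a_i\alpha_i$ therefore satisfies
\begin{equation}\label{eq:energy}
\|d\beta_a\|_{L^2}^2\leq\frac{C|a|^2}{T^2}\int_{\{e^{-2T}\leq\rho\leq e^{-T}\}}\rho^{-6}\leq\frac{C'|a|^2}{T}.
\end{equation}
Once $\chi=1$ on the supports of the $\theta_j$, we also have $\int\beta_a\wedge\theta_j=a_j$.

Fix $T$. By (a), for small $t$ a neighborhood of the support of $\chi$ embeds in $X_t$, and the induced metrics converge smoothly. We regard $\beta_a$ and $\theta_j$ as forms on $X_t$, extended by zero. Let $\beta_a'$ be the coclosed part of $\beta_a$ in the Hodge decomposition of $X_t$. It differs from $\beta_a$ by an exact form, and $\theta_j$ is closed. So $\int\beta_a'\wedge\theta_j=a_j$, and
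\[ \|\beta_a'\|_{L^2}\geq c|a| \]
for small $t$, with $c>0$ independent of $T$. On the other hand, $\langle\Delta\beta_a',\beta_a'\rangle=\|d\beta_a\|_{L^2}^2$.

The forms $\beta_a'$ span a space of dimension $r$. By \eqref{eq:energy} and the min-max principle, the $r$-th eigenvalue $\lambda_r(t)$ of $\Delta$ on two-forms satisfies
\[ \limsup_{t\to0}\lambda_r(t)\leq\frac{C'}{c^2T}. \]
As $T$ is arbitrary, $\lambda_r(t)\to0$. Together with Lemma~\ref{lem:index}, this proves Theorem~\ref{thm:main}.

\subsection{Cubic threefolds}

The Segre cubic
\[ x_0+\dots+x_5=x_0^3+\dots+x_5^3=0 \]
has ten nodes, and its class group has rank six \cite{Dol}. By \cite{LiuXu}, all smooth or nodal cubic threefolds are K-stable. Theorem~\ref{thm:main} applies to a general pencil through the Segre cubic. The nearby smooth members have at least five small positive eigenvalues on two-forms, and index at least five. This proves the first item of Theorem~\ref{thm:examples}.

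\section{Higher dimensional examples}

A divisor given near a transverse node by $z_1=z_3=0$ is not $\bbQ$-Cartier. Its class is then independent of the hyperplane class, so that $r\geq2$. We need K-polystable complete intersections which contain such a divisor.

\subsection{Intersections of quadrics}

Let $n\geq3$ and $\frac{n+1}{3}<l\leq n$, and set $N=n+l+1$. Choose general linear forms $L_i$ on $\bbP^n$ for $1\leq i\leq N$, $i\neq4$, and set
\[ L_4=-L_1-L_2-L_3+tL, \]
where $L$ is another general linear form. The $L_i$ satisfy $l$ independent linear relations. Imposing the same relations on $x_1^2,\dots,x_N^2$ defines an intersection of $l$ quadrics $X_t\subset\bbP^{N-1}$. It is a Galois cover $\pi:X_t\to\bbP^n$, and
\[ K_{X_t}=\pi^*\Big(K_{\bbP^n}+\frac12\sum_iH_i\Big),\qquad H_i=\{L_i=0\}. \]
Since $l\leq n$, it is Fano.

For small $t\neq0$, any $n+1$ of the forms are independent, and $X_t$ is smooth. For $t=0$, a set of at most $n+1$ forms is dependent only if it contains $L_1,\dots,L_4$, and it then satisfies a single relation. So $X_0$ is smooth outside $\{x_1=\dots=x_4=0\}$. Along this non-empty locus it has transverse nodes, with local equation $x_1^2+\dots+x_4^2=0$. The divisor
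\[ x_1+\sqrt{-1}\,x_2=x_3+\sqrt{-1}\,x_4=0 \]
shows that $r\geq 2$.

By Fujita's theorem on hyperplane arrangements \cite{Fuj}, the pair $(\bbP^n,\frac12\sum H_i)$ is K-stable if each linear subspace of codimension $j\in\{1,\dots,n\}$ lies in fewer than $jN/(n+1)$ of the hyperplanes. Here such a subspace lies in at most $j$ of them if $j\leq2$, and in at most $j+1$ if $j\geq3$. The condition holds because $N/(n+1)>4/3$. By \cite{LZ}, K-polystability passes to crepant Galois covers. So $X_t$ is K-polystable for all small $t$, including $t=0$.

Theorem~\ref{thm:main} now gives the second item of Theorem~\ref{thm:examples}. The smooth $X_t$ are simply connected and diffeomorphic to each other, they have the same volume, and $b_2(X_t)=1$. This also proves Corollary~\ref{cor:gap}.

\subsection{A spherical hypersurface}

Let $d=2k\geq4$, $b\geq3$ and $N=db$. Split the coordinates of $\bbC^N$ into $d$ blocks of size $b$, and let $q_i$ be the sum of the squares in the $i$-th block.

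\begin{prop}\label{prop:spherical}
The hypersurface $W=\{q_1\cdots q_k=q_{k+1}\cdots q_d\}\subset\bbP^{N-1}$ is a K-polystable Fano variety.
\end{prop}

We use the following criterion \cite{Del}. Let $W$ be a $\bbQ$-Fano variety, spherical under a reductive group $G$, with anticanonical moment polytope $P$ and valuation cone $\mathcal{V}$. Let $\kappa$ be the sum of the positive roots not orthogonal to $P$. Let $\bar p$ be the barycenter of $P$ for the Duistermaat--Heckman measure, whose density is the product of the pairings with these roots. Then $W$ is equivariantly K-polystable if and only if
\[ \langle\bar p-\kappa,\xi\rangle\leq0\quad\text{for all }\xi\in\mathcal{V}, \]
with equality only for $\xi\in\mathcal{V}\cap-\mathcal{V}$. By \cite{Zhu}, this is equivalent to K-polystability.

\begin{proof}
At a singular point of $W$, in each of the two groups of $k$ blocks, either two of the $q_i$ vanish or a whole block vanishes. This has codimension at least four in $\bbP^{N-1}$, so $W$ is normal.

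Let $G=\SO_b(\bbC)^d\times T$, where the torus $T=\{t_1\cdots t_k=t_{k+1}\cdots t_d\}$ scales the blocks. Let $y_i$ be a highest weight vector among the linear forms in the $i$-th block. We decompose polynomials in each block into harmonic polynomials times powers of $q_i$. This shows that the coordinate ring of $W$ is the direct sum of the simple $G$-modules with highest weight vectors
\[ y^aq^m=\prod_iy_i^{a_i}q_i^{m_i},\qquad a_i,m_i\geq0, \]
where $m$ is taken modulo the vector $(1,\dots,1,-1,\dots,-1)$. Their weights are distinct, so $W$ is spherical. It therefore has rational singularities \cite{Pop}. Being Gorenstein, it is a canonical Fano variety, with $-K_W=\mathcal{O}(d(b-1))$.

We use $(a,m)$ as affine coordinates on weights, and write $|m|=\sum m_i$. The polytope $P$ is given by
\[ a_i\geq0,\qquad m\in\text{the image of }\bbR_{\geq0}^d,\qquad\sum_ia_i+2|m|=d(b-1). \]
The Duistermaat--Heckman density is a multiple of $\prod a_i^{b-2}$. Let $m^0$ be the exponent of $q_1\cdots q_k$, which is the class of $\frac12(1,\dots,1)$.

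The weight $\kappa$ restricts on each orthogonal factor to the weight of $y_i^{b-2}$, and it is trivial on $T$. A polynomial defines an anticanonical section after division by the residue form of the affine cone. On that form, $T$ acts by the character $\prod t_i^b/(t_1\cdots t_k)^2$. This is also the character of $q_1\cdots q_k\prod y_i^{b-2}$. Hence
\[ \kappa=(b-2,\dots,b-2\,;\,m^0). \]

The variable $m$ ranges over a cone of dimension $d-1$. So, after division by $d(b-1)$, the vector $(a_1,\dots,a_d,2|m|)$ follows the Dirichlet distribution with parameters $(b-1,\dots,b-1,d-1)$. The mean of $a_i$ is thus
\[ \frac{d(b-1)^2}{db-1}=b-2+c,\qquad c=\frac{d+b-2}{db-1}>0. \]
The mean of $m$ is invariant under the permutations of the blocks which preserve $W$, so it is a multiple of $m^0$. The equation of $P$ shows that it is $(1-c)m^0$. If $\sigma_i$ denotes the weight of the rational function $y_i^2/q_i$, we obtain
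\[ \bar p-\kappa=\frac c2\sum_{i=1}^d\sigma_i. \]

Let $v$ be a $G$-invariant valuation of $\bbC(W)$. For every harmonic quadric $h$ in the $i$-th block, we have $v(h/q_i)\geq v(y_i^2/q_i)$. Since $q_i^2$ is a sum of squares of such quadrics, $0=v(1)\geq2v(y_i^2/q_i)$. Thus every $\sigma_i$ is non-positive on $\mathcal{V}$, and so is $\bar p-\kappa$.

If equality holds at $\xi\in\mathcal{V}$, then all the $\sigma_i$ vanish at $\xi$. They are independent and $W$ has rank $2d-2$, so their common kernel has dimension $d-2$. The cocharacters of $T$ modulo scalars span a subspace of $\mathcal{V}\cap-\mathcal{V}$ of the same dimension, and this subspace lies in the kernel. So $\xi\in\mathcal{V}\cap-\mathcal{V}$.
\end{proof}

\subsection{Hypersurfaces with transverse nodes}

The variety $W$ has worse singularities than transverse nodes, so we deform it. Let $\mathcal{F}$ be the irreducible family of hypersurfaces
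\[ f_1f_2=f_3f_4,\qquad \deg f_1=\deg f_3=2,\quad\deg f_2=\deg f_4=d-2, \]
in $\bbP^{N-1}$. It contains $W$. Let $Y$ be a general member.

By Bertini's theorem, $Y$ is smooth outside the smooth variety $\{f_1=f_3=0\}$. On this variety, the differential of the equation is $f_2df_1-f_4df_3$. It vanishes only where all the $f_i$ do, and there the $f_i$ are part of a system of local coordinates. So $Y$ has transverse nodes, and the divisor $\{f_1=f_3=0\}$ shows that $r\geq2$. It remains to prove that $Y$ is K-stable.

\begin{lem}\label{lem:git}
A general member of $\mathcal{F}$ is GIT stable.
\end{lem}

\begin{proof}
By openness, one stable member suffices. Let $\zeta$ be a primitive $N$-th root of unity and $\tau_i=\zeta^i$. Consider
\[ F=\Big(\sum_ix_i^2\Big)\Big(\sum_j\tau_j^3x_j^{d-2}\Big)-\Big(\sum_i\tau_ix_i^2\Big)\Big(\sum_j\tau_j^2x_j^{d-2}\Big). \]
The sign changes and the cyclic shift of the coordinates generate an irreducible unitary group which preserves the line $\bbC F$. By Schur's lemma the moment map of $\mathrm{SU}_N$ vanishes at $F$. By the Kempf--Ness theorem, the $\SL_N$-orbit of $F$ is closed.

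We check that the stabilizer is finite. For $i\neq j$, the coefficient of $x_i^2x_j^{d-2}$ in $F$ is $P_i(\tau_j)$, where
\[ P_i(\tau)=\tau^2(\tau-\tau_i)\ \text{ if }d>4,\qquad P_i(\tau)=(\tau-\tau_i)^2(\tau+\tau_i)\ \text{ if }d=4. \]
The space of linear vector fields annihilating $F$ is stable under sign changes. So it is spanned by diagonal fields and by fields of the form $ux_i\partial_j+wx_j\partial_i$ with $i\neq j$.

If $\sum\lambda_ix_i\partial_i$ annihilates $F$, then $2\lambda_i+(d-2)\lambda_j=0$ whenever $\tau_i\neq\pm\tau_j$. Applying this to three indices with pairwise distinct values of $\tau^2$ gives $\lambda_i=0$ for all $i$.

If $ux_i\partial_j+wx_j\partial_i$ annihilates $F$, the coefficient of $x_ix_jx_s^{d-2}$ gives $uP_j(\tau_s)+wP_i(\tau_s)=0$ for all $s\neq i,j$. There are more than three such $s$, and $P_i,P_j$ are distinct monic cubics. Hence $u=w=0$.
\end{proof}

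We now use the moduli stack of K-semistable Fano varieties. It has a good moduli space, and its closed points are the K-polystable varieties \cite{Xu}. Hypersurfaces of degree $d$ in $\bbP^{N-1}$ form an open substack, since $\mathcal{O}(1)$ and its sections extend to small deformations. By Proposition~\ref{prop:spherical}, $W$ is a closed point of the stack. A good moduli space separates disjoint closed substacks. So $W$ has an open neighborhood which consists of hypersurfaces and contains the K-polystable degeneration of each of its members.

The general member $Y$ of $\mathcal{F}$ lies in this neighborhood. Its K-polystable degeneration $Y_0$ is thus a hypersurface in the closure of the orbit of $Y$. A K-polystable hypersurface is GIT polystable, by the computation of the CM line bundle due to Paul and Tian, see \cite[Section~3]{OSS}. By Lemma~\ref{lem:git}, the orbit of $Y$ is closed in the GIT semistable locus. Hence $Y_0\simeq Y$.

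So $Y$ is K-polystable with finite automorphism group, that is, K-stable. K-stability is open \cite{Xu}, so the smooth members near $Y$ of a general pencil through $Y$ are Kähler--Einstein. By Theorem~\ref{thm:main}, those sufficiently close to $Y$ are linearly unstable. This completes the proof of Theorem~\ref{thm:examples}.

\end{document}
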